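\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{cor}{Corollary}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\bW}{\mathbb W}

\begin{document}
\title[The sixth and twelfth moments of the zeta-function]{The sixth and twelfth moments of the Riemann zeta-function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give new bounds for the number of well-spaced points at which $\zeta(1/2+it)$ is large. They lower the exponent of $T$ in the known estimate for $\int_0^T|\zeta(1/2+it)|^k\,dt$ for every $4<k\leq12$. The sixth, eighth and twelfth moments are shown to be $O(T^{19/16+\varepsilon})$, $O(T^{23/16+\varepsilon})$ and $O(T^{2-1/21+\varepsilon})$ respectively.
\end{abstract}
\maketitle

\section{Introduction}
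\noindent
Write the $k$th moment of the Riemann zeta-function as
\begin{equation*}
M_k(T)=\int_0^T|\zeta(1/2+it)|^k\,dt.
\end{equation*}
The Lindel\"of hypothesis asserts that $M_k(T)\ll T^{1+\varepsilon}$ for all $k>0$, and this is known for $k\leq4$. More precisely, $M_4(T)=TP_4(\log T)+E_2(T)$ with a quartic polynomial $P_4$, and Ivi\'c and Motohashi \cite{IM} showed that
\begin{equation}\label{eq:E2}
\int_0^TE_2(t)^2\,dt\ll T^2(\log T)^{C_2}.
\end{equation}
Heath-Brown \cite{HB} proved that $M_{12}(T)\ll T^2(\log T)^{17}$, so that by interpolation
\begin{equation}\label{eq:classical}
M_k(T)\ll T^{1+(k-4)/8+\varepsilon}\qquad(4\leq k\leq12).
\end{equation}
Iwaniec \cite{Iw} found a second route to \eqref{eq:classical}, through fourth moments over short intervals. Following that route, Durkan, Paloj\"arvi and Trudgian \cite{DPT} obtained $C_2=8$ and $M_{12}(T)\ll T^2(\log T)^{15}$.

The exponent in \eqref{eq:classical} was first reduced by de Faveri and Pandey \cite{FP}. They saved a power of $T$ for each $4<k\leq12$, and showed that
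\begin{equation}\label{eq:FP}
M_6(T)\ll T^{\frac54-\frac1{60}+\varepsilon},\qquad M_{12}(T)\ll T^{2-\frac{520}{445121}+\varepsilon}.
\end{equation}
The second saving is about $1/856$. By a different method we increase these two savings to $1/16$ and $1/21$.

Let $R(T,V)$ be the largest size of a $1$-separated subset of $[T,2T]$ on which $|\zeta(1/2+it)|\geq V$. Our main results are the following.

\begin{thm}\label{thm:1}
For $1\leq V\leq T^{1/8}$ and every $\varepsilon>0$, we have
\begin{equation*}
R(T,V)\ll_\varepsilon T^{19/16+\varepsilon}V^{-6}.
\end{equation*}
\end{thm}

\begin{thm}\label{thm:2}
For every $\varepsilon>0$, we have
\begin{equation*}
R(T,V)\ll_\varepsilon
\begin{cases}
T^{26/15+\varepsilon}V^{-52/5}&\text{if }T^{1/8}\leq V\leq T^{23/168},\\
T^{41/21+\varepsilon}V^{-12}&\text{if }V\geq T^{23/168}.
\end{cases}
\end{equation*}
\end{thm}

Together they give a bound for every moment between the fourth and the twelfth.

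\begin{cor}\label{cor:moments}
For fixed $k\in[4,12]$ and $\varepsilon>0$, we have $M_k(T)\ll T^{\vartheta(k)+\varepsilon}$, where
\begin{equation*}
\vartheta(k)=
\begin{cases}
(3k+20)/32&\text{if }4\leq k\leq6,\\
(2k+7)/16&\text{if }6\leq k\leq43/4,\\
(23k+52)/168&\text{if }43/4\leq k\leq12.
\end{cases}
\end{equation*}
\end{cor}

\begin{remark}
The exponent in \eqref{eq:classical} is thus lowered by $1/16$ throughout $6\leq k\leq43/4$. For comparison with \eqref{eq:FP}, we record that
\begin{equation*}
M_6(T)\ll T^{\frac54-\frac1{16}+\varepsilon},\qquad M_8(T)\ll T^{\frac32-\frac1{16}+\varepsilon},\qquad M_{12}(T)\ll T^{2-\frac1{21}+\varepsilon}.
\end{equation*}
Theorem \ref{thm:1} is stronger than the fourth moment bound $R(T,V)\ll T^{1+\varepsilon}V^{-4}$ once $V>T^{3/32}$. The corresponding threshold in \cite{FP} is $T^{7/60}$.
\end{remark}

\begin{remark}
By Cauchy's inequality, the case $k=8$ gives
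\begin{equation*}
\int_T^{2T}\bigl(E_2(t+G)-E_2(t)\bigr)^2\,dt\ll G^2T^{23/16+\varepsilon}\qquad(1\leq G\leq T).
\end{equation*}
For $G\leq T^{9/32-\varepsilon}$ this is better than what follows from \eqref{eq:E2}.
\end{remark}

We regard $|\zeta(1/2+it)|^2$ as the Mellin transform of a distribution invariant under $SL(2,\mathbb Z)$. A large set $S$ of large values must then correlate with its own images under matrices of moderate size. Similar uses of the modular group go back to Bombieri and Iwaniec \cite{BI} and Jutila \cite{Ju}, and, in the language of representations, to Bernstein and Reznikov \cite{BR}. A trivial estimate for the correlations recovers Heath-Brown's exponent. As in \cite{GM,FP}, the task is to find cancellation off the diagonal.

In \cite{FP} this is done by means of Atkinson's formula and additive energy. Here we attach an oscillatory integral to each close pair of points of $S$, and view the pairs as a measure on the plane. Refined decoupling, used in the manner of Carbery, Iliopoulou and Wang \cite{CIW}, handles pairs that meet no more than the expected number of wave packets. The high--low method of Guth, Solomon and Wang \cite{GSW} handles the others. For Theorem \ref{thm:2} we average over the matrices instead. The estimate \eqref{eq:E2} limits the clustering of $S$ throughout.

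We fix a small $\varepsilon>0$, put $\delta=\varepsilon/4$, and take $\eta>0$ sufficiently small in terms of $\varepsilon$. The notation $X\lesssim Y$ means that $X\ll T^{C\eta}Y$ for an absolute constant $C$. A quantity is \emph{negligible} if it is $O(T^{-A})$ for every $A$; negligible tails of sums and transforms are also understood to decay rapidly. A function \emph{has scale} $\rho$ if its $j$th derivative is $\ll_jT^{C(j+1)\eta}\rho^{-j}$ for all $j\geq0$. Unmarked norms are $L^2$-norms.

\section{Proof of Theorem \ref{thm:1}}
Both theorems are proved by contradiction, and everything before Lemma \ref{lem:weighted} is common to the two proofs. We begin with the consequence of \eqref{eq:E2} that we need.

\begin{Lem}\label{lem:short}
If $\mathcal A\subset[T/2,3T]$ is covered by $P$ intervals of length $G\geq1$, then
\begin{equation*}
\int_{\mathcal A}|\zeta(1/2+it)|^4\,dt\lesssim PG+T(P/G)^{1/2}.
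\end{equation*}
The same bound holds for the sum of $|\zeta(1/2+it)|^4$ over a $1$-separated subset of $\mathcal A$.
\end{Lem}

\begin{proof}
We may assume that $G\leq T/8$ and that the intervals belong to a grid. For $0\leq u\leq G$, positivity shows that the integral over $[a,a+G]$ is
\begin{equation*}
\ll G\log^4T+|E_2(a-u)|+|E_2(a+G+u)|.
\end{equation*}
Average over $u$, sum over the intervals, and apply Cauchy's inequality and \eqref{eq:E2}. The second assertion follows from \cite[(4.5)]{IM}, namely
\begin{equation*}
|\zeta(1/2+it)|^4\ll(\log t)\Bigl(1+\int_{t-1/3}^{t+1/3}|\zeta(1/2+iu)|^4\,du\Bigr).\qedhere
\end{equation*}
\end{proof}

Let $T$ be large, and suppose that $|\zeta(1/2+it)|\geq V$ on a $1$-separated set $S\subset[T,2T]$ of $\lceil R\rceil$ points. Put
\begin{equation*}
U=V^4T^{-\delta},\qquad n=\frac{T}{RU},\qquad D=\frac{T^2}{RU^3},
\end{equation*}
so that
\begin{equation*}
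DU^2=Tn,\qquad DU=Rn^2,\qquad DT=R^2n^3.
\end{equation*}
Lemma \ref{lem:short} gives $RV^4\lesssim T$, whence $n\geq T^{\delta/2}$. We assume that
\begin{equation}\label{eq:standing}
T^{1/25}\leq D\leq R^{2/5},\qquad U\geq n^2T^{1/25},
\end{equation}
and will verify this in each application.

For $F\in C_c^\infty(\mathbb R)$ and $\Re s>1$, define $\cE(F)=\cE_s(F)$ by
\begin{equation}\label{eq:Edef}
\cE(F)=\sum_{b\geq1}\sum_{a\in\mathbb Z}\frac{F(a/b)}{b^{2s}}
=\zeta(2s-1)\widehat F(0)+\sum_{l\neq0}\widehat F(l)\sum_{b\mid l}b^{1-2s}.
\end{equation}
The second expression comes from Poisson summation and continues $\cE$ to all $s\neq1$. For $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in SL(2,\mathbb Z)$, let $(F|\gamma)(x)=|cx+d|^{-2s}F(\gamma x)$. Since $\gamma$ permutes $\mathbb Z^2$, we have
\begin{equation}\label{eq:invariance}
\cE(F|\gamma)=\cE(F)\qquad\text{if }\gamma\infty\notin\operatorname{supp}F.
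\end{equation}
When $s=1/2+ir$, the map $F\mapsto F|\gamma$ preserves the $L^2$-norm. For such $s$, and for $F$ supported in $[1/2,2]$, put $\widetilde F(t)=\int F(x)x^{-1/2-it}\,dx$. Mellin inversion in the first expression in \eqref{eq:Edef}, followed by continuation in $s$, gives
\begin{equation}\label{eq:Mellin}
\begin{split}
\cE(F)&=\frac1{2\pi}\int\widetilde F(t)\zeta(1/2-it)\zeta(1/2+2ir+it)\,dt\\
&\qquad+\zeta(2s-1)\int F(x)(1+x^{2s-2})\,dx.
\end{split}
\end{equation}
Let $\kappa>0$ be a small absolute constant, to be fixed in the proof of Lemma \ref{lem:pairs}.

\begin{Lem}\label{lem:regular}
After replacing $S$ by a subset of size $\gtrsim R$, we can find a non-decreasing function $N(G)\geq1$, defined for $G\geq1$, such that the following hold.
\begin{enumerate}
\item[(i)] Each interval of length $G$ contains $\lesssim N(G)$ points of $S$, and $S$ is covered by $\lesssim R/N(G)$ such intervals. Also $N(G)\lesssim(G/G')N(G')$ for $G\geq G'\geq1$.
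\item[(ii)] We have $N(G)\lesssim G/U+T^{-\delta}D^{1/2}$.
\item[(iii)] There are $s=1/2+ir$ with $|r|\leq T^\eta$, and a function $w$ with bounded derivatives supported in $[1-\kappa,1+\kappa]$, such that $f(x)=w(x)\sum_{t\in S}x^{it}$ satisfies $|\cE(f)|\gtrsim RV^2$ and $\|f\|^2\ll R$.
\end{enumerate}
\end{Lem}

\begin{proof}
Truncate the Dirichlet series smoothly at $T^2$ and apply a partition of unity. Up to $O(1)$, this writes $\zeta(1/2+it)$ as a sum of $O(\log T)$ terms
\begin{equation*}
Z(t)=\sum_aa^{-1/2-it}w_0(a/M),
\end{equation*}
where $M\leq T^2$ and $w_0$ is a fixed real bump function supported in $[1,1+\kappa]$. Pass to a subset on which $|Z(t)|\gtrsim V$ for a single $M$.

Let $K=\lceil T^\eta\rceil$, and consider the nested grids of intervals of length $K^j$, stopping once $K^j>2T$. For $j=0,1,\ldots$ in turn, keep only the intervals containing between $N_j$ and $2N_j-1$ surviving points, where $N_j$ is the power of two that retains the most points. Whole intervals are discarded, so the earlier counts are unaffected, and we lose only a power of $\log T$. Set $N(G)=N_j$ for the largest available $j$ with $K^j\leq G$. This gives (i).

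For (ii), suppose that $N(G)>G/U$. Lemma \ref{lem:short}, with intervals of length $N(G)U$, gives
\begin{equation*}
T^\delta RU=RV^4\lesssim RU+\frac{TR^{1/2}}{N(G)U^{1/2}},
\end{equation*}
and so $N(G)\lesssim T^{-\delta}D^{1/2}$.

For (iii), put $w_s(x)=x^{-1/2}\int_0^\infty w_0(xz)w_0(z)z^{2s-2}\,dz$. On opening the square we find
\begin{equation*}
RV^2\lesssim\sum_{t\in S}|Z(t)|^2=\frac1{\pi i}\int_{(2)}M^{2s-1}\cE_s\Bigl(w_s(x)\sum_{t\in S}x^{it}\Bigr)\,ds.
\end{equation*}
Move the contour to $\Re s=1/2$. The residue at $s=1$ is negligible, by integration by parts in $x$. Since $w_s$ and its derivatives decay rapidly in $\Im s$, some $s$ is as required. The bound for $\|f\|$ holds because $S$ is $1$-separated.
\end{proof}

Choose $H$ with $D\lesssim N(H)\lesssim D$, and set
\begin{equation*}
\sigma=\frac{RH}{DT},\qquad\Delta=\frac{Tn}{H}=\frac{U}{\sigma n},\qquad J=N(\Delta).
\end{equation*}
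Thus $\sigma$ is roughly the proportion of intervals of length $H$ that meet $S$. Lemma \ref{lem:regular} gives $DU\lesssim H\lesssim DT/R$. With \eqref{eq:standing}, it follows that
\begin{equation}\label{eq:scales}
n^{-1}\lesssim\sigma\lesssim1,\qquad\sigma R\Delta n^2=T,\qquad\min\{\Delta/n,\,H/\Delta,\,T/H\}\gtrsim T^{1/25}.
\end{equation}

Let $\Delta'=\Delta T^{C_0\eta}$, with $C_0$ a large constant. Cover $S$ by $\lesssim R/J$ grid intervals of length $\Delta$, and sum bump functions of width $O(\Delta')$ centred on them. We obtain a function $\nu\geq0$ of scale $\Delta$, with $\nu\geq1$ within $2\Delta'$ of $S$, such that
\begin{equation}\label{eq:nu}
\|\nu\|_1\lesssim R\Delta/J,\qquad\int_a^{a+G}\nu(t)\,dt\lesssim\min\{G,\Delta N(G)\}\quad(G\geq1).
\end{equation}
Finally, put
\begin{equation*}
u_\gamma(x)=w_1(x)w_2(cx+d)(f|\gamma)(x).
\end{equation*}
Here $w_1$ and $w_2$ are fixed bump functions, equal to one on $[1-3\kappa,1+3\kappa]$ and $[1/16,6]$, and supported in $[1-4\kappa,1+4\kappa]$ and $[1/20,7]$, respectively.

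The next lemma shows that the transforms $\widetilde u_\gamma$ have excess mass near $S$. Its proof uses a weighted form of Cauchy's inequality, so that nothing is lost when $\sigma$ is small.

\begin{Lem}\label{lem:return}
With $\gamma\neq1$ running over the matrices with $c\ll n$, we have
\begin{equation*}
\Sigma:=\sum_\gamma\int|\widetilde u_\gamma(t)|^2\nu(t)\,dt\gtrsim T^{2\delta}\frac{R}{\sigma n}.
\end{equation*}
\end{Lem}

\begin{proof}
Let $g$ run over the matrices in $SL(2,\mathbb Z)$ with $n\leq c_g\leq2n$, $0\leq a_g<c_g$ and $|d_g|\leq5n$. Take a smooth $\chi\geq0$, supported in $[1,4]$ and equal to one on $[3/2,7/2]$. For $1/2\leq x\leq2$, put
\begin{equation*}
\chi_g(x)=\frac{\chi(c_gx+d_g)}{\sum_{g'}\chi(c_{g'}x+d_{g'})}.
\end{equation*}
Each prime value of $c_{g'}$ contributes at least one to the denominator, which is therefore $\gg n/\log n$. Hence $n\chi_g$ has scale $1/n$.

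Put $f_g=(\chi_gf)|g^{-1}$. Then $\cE(f)=\sum_g\cE(f_g)$ by \eqref{eq:invariance}, and $\sum_g\|f_g\|^2\lesssim R/n$. We may write
\begin{equation*}
f_g(y)=A_g(y)\sum_{t\in S}e^{it\theta_g(y)},\qquad\theta_g(y)=\log(g^{-1}y).
\end{equation*}
Here $nA_g$ has scale $1/n$, and is supported where $a_g/c_g-y\asymp1/n$. In that region $\theta_g'\asymp1$ and $\theta_g^{(j)}\ll n^{j-1}$.

We now localise in both position and frequency. Fix a real bump function $\psi$ with $\sum_{j\in\mathbb Z}\psi(y-j)^2=1$. For $q=(j,l)\in\mathbb Z^2$, let $P_q$ be multiplication by $\psi_j(y)=\psi(\Delta y-j)$, followed by the Fourier multiplier $e^{izy}\mapsto\psi(z/H-l)e^{izy}$. Then $\sum_qP_q^*P_q$ is the identity, and consequently $\|\sum_qP_q^*v_q\|^2\leq\sum_q\|v_q\|^2$ for any $v_q$.

Write $g\sim q$ if the supports of $\psi_j$ and $A_g$ meet and $|lH-t\theta_g'(j/\Delta)|\leq HT^\eta$ for some $t\in S$. On the support of $\psi_j$, the derivative $t\theta_g'$ varies by $O(Tn/\Delta)=O(H)$. We use three facts.
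\begin{enumerate}
\item[(a)] Unless $g\sim q$, the function $P_qf_g$ is negligible.
\item[(b)] If $g\sim q$ and $\|v\|\leq1$, the Mellin transform of $(P_q^*v)|g$ is negligible at distance more than $HT^{2\eta}$ from $S$.
\item[(c)] The Mellin transform of $(P_q^*P_qf_g)|g$ is negligible at distance more than $\Delta'$ from $S$.
\end{enumerate}
The first two follow by repeated integration by parts, in view of \eqref{eq:scales}. For (c), note that the multiplier has a kernel $k(z)\ll_AH(1+H|z|)^{-A}$. Thus $P_q^*P_q$ sends $A_ge^{it\theta_g}$ to $e^{it\theta_g(y)}$ times
\begin{equation*}
\psi_j(y)\int k(z)(\psi_jA_g)(y-z)e^{it(\theta_g(y-z)-\theta_g(y))}\,dz.
\end{equation*}
The $h$th derivative in $y$ of the last exponent is $\ll Tn^h|z|\ll H|z|\Delta^h$ for $h\geq1$. The new amplitude therefore has scale $1/\Delta$, and (c) follows.

By (a) we may restrict to $j\ll\Delta$ and $l\ll T/H$. Define $\xi_q\in L^2(\mathbb R)$ by $\cE(P_q^*v)=\langle v,\xi_q\rangle$, let $n_q$ be the number of $g$ with $g\sim q$, and put $W_q=n_q+\sigma n$. We claim that
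\begin{equation}\label{eq:xi}
\sum_qW_q\|\xi_q\|^2\lesssim\sigma nT.
\end{equation}
Indeed, $F=\sum_qP_q^*\xi_q$ has bounded support, and $\widehat F$ is negligible beyond $O(T)$. So \eqref{eq:Edef} gives $\sum_q\|\xi_q\|^2=\cE(F)\lesssim T^{1/2}\|F\|$, whence $\sum_q\|\xi_q\|^2\lesssim T$.

Next let $\Lambda=\sum_qn_q\|\xi_q\|^2$ and take $F=\sum_g\bigl(\sum_{q\sim g}P_q^*\xi_q\bigr)|g$. Then $\cE(F)=\Lambda$. The term belonging to $g$ is supported in
\begin{equation*}
X_g=\{x:|x-1|\leq2\kappa,\ 1/2\leq c_gx+d_g\leq5\}.
\end{equation*}
Each point lies in $O(n)$ of these sets, so $\|F\|^2\ll n\Lambda$. By Lemma \ref{lem:short}, the integral of $|\zeta|^4$ over the $2HT^{2\eta}$-neighbourhood of $S$ is $\lesssim\sigma T+\sigma^{1/2}T^{3/2}/H$. This is $\lesssim\sigma T$, because $\sigma H^2\gtrsim D^2U^2/n=DT$. Now (b) and \eqref{eq:Mellin} give $\Lambda^2\lesssim\sigma T\|F\|^2$, which proves \eqref{eq:xi}.

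Up to a negligible error, $\cE(f)=\sum_q\langle\sum_{g\sim q}P_qf_g,\xi_q\rangle$. By Cauchy's inequality and \eqref{eq:xi},
\begin{equation}\label{eq:Cauchy}
R^2V^4\lesssim\sigma nT\sum_q\frac1{W_q}\Bigl\|\sum_{g\sim q}P_qf_g\Bigr\|^2
\lesssim\frac{TR}n+\sigma nT\sum_{g\neq g'}|\langle f_g,K_{g,g'}\rangle|,
\end{equation}
where $K_{g,g'}=\sum_{q\sim g,\,q\sim g'}W_q^{-1}P_q^*P_qf_{g'}$. Since $n_qW_q^{-2}\leq(\sigma n)^{-1}$, we have
\begin{equation}\label{eq:K}
\sum_{g,g'}\|K_{g,g'}\|^2\leq\frac1{\sigma n}\sum_{g'}\|f_{g'}\|^2\lesssim\frac R{\sigma n^2}.
\end{equation}

Apply $g'$ to both entries of the inner product in \eqref{eq:Cauchy}, and put $\gamma=g^{-1}g'$. If $K_{g,g'}\neq0$, then $a_g/c_g-a_{g'}/c_{g'}\ll1/n$, so the lower left entry of $\gamma$ is $O(n)$. The function $K_{g,g'}|g'$ is supported in $X_{g'}$. Let $\chi_{g'}^*$ be a cut-off of scale $1/n$, equal to one there and supported where $|x-1|\leq3\kappa$ and $1/4\leq c_{g'}x+d_{g'}\leq6$. Since $c_{g'}x+d_{g'}=(c_g\gamma x+d_g)(cx+d)$, we have
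\begin{equation*}
\chi^*_{g'}\cdot(f_g|g')=b_{g,g'}u_\gamma,\qquad b_{g,g'}(x)=\chi_{g'}^*(x)\chi_g(\gamma x)w_1(\gamma x).
\end{equation*}
Here $nb_{g,g'}$ has scale $1/n$, and $\sum|b_{g,g'}(x)|^2\lesssim1/n$ when the sum is over the pairs with a given $\gamma$.

Let $\Pi_1$ and $\Pi_2$ be the orthogonal projections which restrict the Mellin transform to the $\Delta'$- and $2\Delta'$-neighbourhoods of $S$. By (c), the inner product is at most $\|K_{g,g'}\|\,\|\Pi_1(b_{g,g'}u_\gamma)\|$. As $n\leq\Delta$, the second norm is at most $\|b_{g,g'}\Pi_2u_\gamma\|$. Both statements hold up to negligible errors. Summing with the help of \eqref{eq:K}, we deduce from \eqref{eq:Cauchy} that
\begin{equation*}
R^2V^4\lesssim\frac{TR}n+\sigma nT\Bigl(\frac R{\sigma n^2}\cdot\frac\Sigma n\Bigr)^{1/2}
=\frac{TR}n\Bigl(1+\Bigl(\frac{\sigma n\Sigma}R\Bigr)^{1/2}\Bigr).
\end{equation*}
The left-hand side equals $T^{1+\delta}R/n$, and the lemma follows.
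\end{proof}

We next turn $\Sigma$ into a sum over pairs $p=(t_1,t_2)=(Tu_1^2,Tu_2^2)$ of points of $S$. Put $\Theta(u,v)=\frac12(u^2/v^2+v^2/u^2)$. For an integer $B\geq1$ and a real number $\tau$, define
\begin{align*}
\Phi_{B,p}(\omega)&=\sqrt8\,T\int_1^\omega\int_{u_2}^{u_1}\bigl(B+\Theta(u,v)\bigr)^{-1/2}\,du\,dv,\\
I_B(p)&=\int\nu(t)t^{i\tau}\exp\bigl(i\Phi_{B,p}(\sqrt{t/T})\bigr)\,dt.
\end{align*}

\begin{Lem}\label{lem:pairs}
There are $\tau$, $m$ and $G$, with $1\leq m\ll n$ and $\Delta\leq G\lesssim Tm/\Delta$, such that
\begin{equation*}
\cS:=\frac1{mnR^2\Delta}\sum_{m^2\leq B<2m^2}\ \sum_{G<t_1-t_2\leq2G}|I_B(p)|\geq T^\delta.
\end{equation*}
\end{Lem}

\begin{proof}
Suppose that $\gamma\neq1$ and $u_\gamma\neq0$. We work on the interval where $|x-1|\leq5\kappa$, $|\gamma x-1|\leq2\kappa$ and $1/30\leq cx+d\leq8$. The contribution of $t\in S$ to $\widetilde u_\gamma(t')$ is an integral with phase $t\log\gamma x-t'\log x$, whose derivative is
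\begin{equation*}
\frac1x\Bigl(\frac t{\varrho(x)}-t'\Bigr),\qquad\text{where}\quad\varrho(x)=\frac{(ax+b)(cx+d)}x\asymp1.
\end{equation*}
Set $B=-(ad+bc)$. Since $4abcd=B^2-1$, direct calculation gives
\begin{equation}\label{eq:rho}
(x\varrho')^2=\varrho^2+2B\varrho+1,\qquad\frac{x\varrho'}\varrho=\frac{2cx}{cx+d}+O(1).
\end{equation}
If $|c|$ exceeds an absolute constant, these imply that $B\geq1$ and $B\asymp c^2$. Otherwise all entries of $\gamma$ are bounded, and $a+b=c+d+O(\kappa)$. For small $\kappa$ this forces $a+b=c+d=1$, so that $c\neq0$ and $B=2c^2-1$. In every case, therefore, $1\leq B\asymp c^2$ and $|\varrho'|\asymp|c|$. Moreover, $B$ determines $ad$ and $bc$, so each $B$ arises from $\lesssim1$ matrices.

The amplitude has scale $1/|c|$, and its support has length $O(1/|c|)$. After rescaling, stationary phase with large parameter $T/|c|$ gives
\begin{equation*}
\widetilde u_\gamma(t')=(T|c|)^{-1/2}\sum_{t\in S}A_\gamma(t,t')e^{i\Psi_\gamma(t,t')}
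\end{equation*}
for $t'\asymp T$, up to a negligible error. Here $A_\gamma$ has scale $T$ in both variables, and $\Psi_\gamma$ is the value of the phase at the point where $\varrho(x)=t/t'$. We have $\partial_{t'}\Psi_\gamma=-\log x$, and so by \eqref{eq:rho}
\begin{equation*}
\partial_t\partial_{t'}\Psi_\gamma=\pm(t^2+2Btt'+t'^2)^{-1/2}.
\end{equation*}
Hence $\Psi_\gamma(t_1,t')-\Psi_\gamma(t_2,t')$ differs from $\pm\Phi_{B,p}(\sqrt{t'/T})$ by a constant.

Open the square in $\Sigma$, and consider the terms with $m^2\leq B<2m^2$. There are $\lesssim RJ$ pairs with $|t_1-t_2|\leq\Delta$. By \eqref{eq:nu} and \eqref{eq:scales} they contribute $\lesssim mR^2\Delta/T\ll R/(\sigma n)$. For the other pairs, the derivative of the phase in $t'$ has size $|t_1-t_2|/(Tm)$. As $\nu$ has scale $\Delta$, the integral is negligible unless $|t_1-t_2|\lesssim Tm/\Delta$.

Split these pairs dyadically, and remove $A_\gamma(t_1,t')\overline{A_\gamma(t_2,t')}$ by Mellin inversion in $t'$. For some $\tau$, $m$ and $G$ we obtain
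\begin{equation*}
\Sigma\lesssim\frac R{\sigma n}+\frac{nR^2\Delta}T\cS=\frac R{\sigma n}(1+\cS).
\end{equation*}
Lemma \ref{lem:return} completes the proof.
\end{proof}

To reach a contradiction it now suffices to prove that $\cS\lesssim1$. Put
\begin{equation*}
N=N(G),\qquad G'=\frac{Tm}G,\qquad\beta=\min\Bigl\{1,\frac{\Delta N(G')}{G'}\Bigr\},\qquad\lambda=\frac G{m^3},\qquad G_*=UD^{1/2}.
\end{equation*}
There are $\lesssim RN$ pairs in $\cS$. Both $G$ and $G'$ are $\lesssim H$, and $G_*^2=Tn$. Lemma \ref{lem:regular}(ii) therefore gives
\begin{equation}\label{eq:cases}
\begin{aligned}
&N\lesssim D^{1/2},&&\sigma m\beta\lesssim1&&\text{if }G\leq G_*,\\
&N\lesssim\min\{D,G/U\},\qquad&&\sigma m\beta\lesssim G/G_*\qquad&&\text{if }G>G_*.
\end{aligned}
\end{equation}

The phase in $I_B(p)$ has derivative $O(1/G')$. With negligible error we may thus replace $\nu(t)t^{i\tau}$ by its smooth truncation to frequencies $\ll T^\eta/G'$, after inserting a fixed smooth cut-off $W(\omega)$ which equals one on the support of $\nu(T\omega^2)$. By \eqref{eq:nu}, the truncation is $\lesssim\beta$ pointwise. Substituting $t=T\omega^2$, we obtain
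\begin{equation}\label{eq:h}
I_B(p)=\int h(\omega)W(\omega)e^{i\Phi_{B,p}(\omega)}\,d\omega,\qquad\|h\|^2\lesssim\frac{T\beta R\Delta}J,
\end{equation}
where $h$ is independent of $B$ and $p$. For later use, note from \eqref{eq:scales} that
\begin{equation}\label{eq:normal}
\frac{RN\|h\|^2}{(nR^2\Delta)^2}\lesssim\frac{\sigma N\beta}{JR}.
\end{equation}

If $U/n\geq T^{0.35}$, we may also simplify the phase in \eqref{eq:h} so that
\begin{equation}\label{eq:midpoint}
\Phi_{B,p}'(\omega)=\alpha\bigl(B+\Theta(u,\omega)\bigr)^{-1/2},\qquad u=\frac{u_1+u_2}2,\quad\alpha=\sqrt8\,T(u_1-u_2).
\end{equation}
Here $G\leq\alpha\leq3G$. Indeed, the error in the midpoint rule and all its derivatives are $\ll G^3T^{-2}m^{-3}\lesssim T/\Delta^3$, and so are bounded. A Fourier expansion removes this error at the cost of multiplying $h$ by a single function of modulus one.

The next lemma is the analytic input for Theorem \ref{thm:1}. Let $\phi(x,\omega)$ be smooth on a neighbourhood of $Q\times\operatorname{supp}W$, where $Q\subset\mathbb R^2$ is a fixed rectangle. Suppose that all its derivatives are bounded, and that
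\begin{equation}\label{eq:curvature}
|\det(\partial_\omega\nabla_x\phi,\ \partial_\omega^2\nabla_x\phi)|\gg1.
\end{equation}
For $T^{1/5}\leq\lambda\leq T$, put $\mathcal Th(x)=\int h(\omega)W(\omega)e^{i\lambda\phi(x,\omega)}\,d\omega$.

\begin{Lem}\label{lem:weighted}
Let $\lambda^{-1/2}\leq\ell\leq1$. Let $\mu$ be a measure on $Q$ of total mass $|\mu|$. Suppose that discs of radius $1/\lambda$ have mass at most $A_0$, and that discs of radius $\rho$ have mass at most $A_1\rho$ whenever $\lambda^{-1/2}\leq\rho\leq\ell$. Then
\begin{equation*}
\int|\mathcal Th|\,d\mu\lesssim|\mu|^{1/2}\|h\|\biggl\{\Bigl(\frac{A_0A_1^2}{\lambda\ell^2}\Bigr)^{1/6}+\Bigl(\frac{A_1^2}\lambda\Bigr)^{1/4}\biggr\}.
\end{equation*}
\end{Lem}

\begin{proof}
We may assume that $W$ is supported in a short fixed interval. Cut it smoothly into arcs $\theta$ of length $\asymp\lambda^{-1/2}$, with centres $\omega_\theta$, and expand $h$ in a Fourier series on each. The coefficients satisfy $\sum|a_{\theta,v}|^2\ll\lambda^{1/2}\|h\|^2$. The term $a_{\theta,v}e^{iv\lambda^{1/2}\omega}$ produces a wave packet of size $O(|a_{\theta,v}|\lambda^{-1/2})$, which is negligible outside the tube
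\begin{equation*}
\{x:|\partial_\omega\phi(x,\omega_\theta)+v\lambda^{-1/2}|\leq T^\eta\lambda^{-1/2}\}.
\end{equation*}
It suffices to treat the sum $F$ of a family $\bW$ of packets with $|a_{\theta,v}|\asymp a$. Then
\begin{equation}\label{eq:packets}
a^2|\bW|\ll\lambda^{1/2}\|h\|^2.
\end{equation}

We use the following refined decoupling theorem. If $Y$ is a union of squares of side $\lambda^{-1/2}$, each meeting $O(k)$ of the tubes, then
\begin{equation}\label{eq:decoupling}
\int_Y|F|^6\,dx\lesssim k^2|\bW|a^6\lambda^{-7/2}.
\end{equation}
Here $a^6\lambda^{-7/2}$ is the size of the integral of the sixth power of one packet. For straight tubes this is due to Guth, Iosevich, Ou and Wang \cite[Theorem 4.2]{GIOW}. The variable coefficient case is due to Iosevich, Liu and Xi \cite[Section 5]{ILX}; see also \cite[Section 3]{BHR} for operators of the present form. The constants depend on $\phi$ only through the bounds for its derivatives and the constant in \eqref{eq:curvature}.

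Let $\cM(x)=\sum_\theta k_\theta(\partial_\omega\phi(x,\omega_\theta))$ be a smooth count of the tubes. Here $k_\theta$ is a sum of non-negative bumps of scale $\lambda^{-1/2}$, one for each tube belonging to $\theta$, and each bump equals one on a large constant dilate of its tube. Then
\begin{equation*}
|F|\ll a\lambda^{-1/2}\cM,\qquad\sum_\theta\bigl(\|k_\theta\|_1+\|k_\theta\|^2\bigr)\lesssim|\bW|\lambda^{-1/2},
\end{equation*}
the first up to a negligible error. Define $\cM_\rho$ by truncating each $k_\theta$ smoothly to frequencies $\ll1/\rho$.

First consider the points where $\cM\leq2|\cM_\ell|$. A curved strip of width $\ell$ has mass $O(A_1)$, so $\int|\cM_\ell|\,d\mu\lesssim|\bW|\lambda^{-1/2}A_1/\ell$. Thus the set $Y_k$ of these points with $\cM\asymp k$ satisfies
\begin{equation*}
k\mu(Y_k)\lesssim|\bW|\lambda^{-1/2}A_1/\ell.
\end{equation*}
After a smooth cut-off, $F$ has frequencies $O(\lambda)$. Hence $|F(x)|^6$ is $\lesssim$ its mean over the disc of radius $T^\eta/\lambda$ about $x$, up to a negligible error. H\"older's inequality, \eqref{eq:decoupling} and \eqref{eq:packets} give
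\begin{equation*}
\Bigl(\int_{Y_k}|F|\,d\mu\Bigr)^6\lesssim|\mu|^3\mu(Y_k)^2\cdot A_0\lambda^2\cdot k^2|\bW|a^6\lambda^{-7/2}
\lesssim|\mu|^3\|h\|^6\frac{A_0A_1^2}{\lambda\ell^2}.
\end{equation*}
Summing over dyadic $k$ produces the first term in the lemma.

At the remaining points $\cM\leq2|\cM-\cM_\ell|$. Up to a negligible error, $\cM-\cM_\ell$ is the sum of $L_\rho=\cM_{\rho/2}-\cM_\rho$ over dyadic $\rho$ with $\lambda^{-1/2}\lesssim\rho\leq\ell$. The part of $L_\rho$ belonging to $\theta$ is a superposition of the functions $\exp(iz\partial_\omega\phi(x,\omega_\theta))$ with $|z|\asymp1/\rho$. By \eqref{eq:curvature}, the difference of two such phases has gradient of size
\begin{equation*}
|z-z'|+|\omega_\theta-\omega_{\theta'}|/\rho,
\end{equation*}
and its higher derivatives are no larger. The parts belonging to $\theta$ and $\theta'$ therefore have negligible inner product, with a smooth cut-off in $x$, unless $|\omega_\theta-\omega_{\theta'}|\lesssim\rho$. It follows that
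\begin{equation*}
\|L_\rho\|^2\lesssim\rho\lambda^{1/2}\sum_\theta\|k_\theta\|^2\lesssim\rho|\bW|.
\end{equation*}
Since $L_\rho$ has frequencies $\lesssim1/\rho$, we obtain $\int|L_\rho|^2\,d\mu\lesssim(A_1/\rho)\|L_\rho\|^2\lesssim A_1|\bW|$. The remaining points thus contribute $\lesssim a\lambda^{-1/2}(|\mu|A_1|\bW|)^{1/2}$. By \eqref{eq:packets}, this gives the second term.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Suppose that a set $S$ exists with $R=T^{19/16+\varepsilon}V^{-6}$. Then
\begin{equation*}
n=T^{-3/16-3\varepsilon/4}V^2,\qquad D=T^{13/16-\varepsilon/4}V^{-6}.
\end{equation*}
Since $n\geq1$, we have $T^{3/32}\leq V\leq T^{1/8}$, and so
\begin{equation}\label{eq:range1}
Rn^3\leq T^{5/8},\qquad n\leq T^{1/16},\qquad n\leq D.
\end{equation}
Also $U/n\geq T^{3/8}$, $\lambda\gtrsim U/n^4\geq T^{1/4}$ and $H\lesssim Rn^3\leq T^{5/8}$. In particular \eqref{eq:standing} holds, and we may use \eqref{eq:midpoint}.

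Fix $B$. To a pair $p$ attach an integer $j$ and a point $x=(x_1,x_2)$ by
\begin{equation*}
\alpha B^{-1/2}=\lambda(j+x_1),\qquad|x_1|\leq1/2,\qquad x_2=u.
\end{equation*}
Then $1\leq j\asymp B$, and $\Phi_{B,p}(\omega)=\lambda j\omega+\lambda\phi(x,\omega)$ up to a constant, where
\begin{equation*}
\partial_\omega\phi=X:=(j+x_1)\bigl(1+\Theta(x_2,\omega)/B\bigr)^{-1/2}-j,\qquad\phi(x,1)=0.
\end{equation*}
All derivatives of $\phi$ are bounded, uniformly in $j$ and $B$. With $z=2\log(x_2/\omega)$ we have
\begin{equation*}
\partial_{x_1}X\asymp1,\qquad\frac{\partial_{x_2}X}{\partial_{x_1}X}=-\frac{j+x_1}{x_2}\cdot\frac{\sinh z}{B+\cosh z}.
\end{equation*}
The derivative of the last fraction in $z$ is $(1+B\cosh z)/(B+\cosh z)^2\asymp1/B$. This proves \eqref{eq:curvature}.

For a given $j$, only the part $h_j$ of $h$ with frequencies $-\lambda j+O(\lambda)$ contributes to \eqref{eq:h}, and $\sum_j\|h_j\|^2\ll\|h\|^2$. Let $\mu_j$ count the points $x$ arising from the pairs with this $j$.

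If $x$ lies in a disc of radius $\rho$, then $t_1$ lies in an interval of length $O(\rho T)$. For each $t_1$, the point $t_2$ then lies in an interval of length $O(\rho G/m^2)$. By Lemma \ref{lem:regular}(i), we may apply Lemma \ref{lem:weighted} to $\mu_j$ with
\begin{equation*}
A_0\lesssim\frac{JT}{\lambda\Delta}\cdot m,\qquad A_1\lesssim\frac{RJ}\sigma,\qquad\ell=\min\Bigl\{1,\frac{\Delta m^2}G\Bigr\}.
\end{equation*}
For $A_0$ we used $T/\lambda\gtrsim\Delta$. For $A_1$ we used $\rho T\gtrsim TH^{-1/2}\gtrsim H$, which gives $N(\rho T)\lesssim\rho TD/H=\rho R/\sigma$. The condition $\ell\geq\lambda^{-1/2}$ holds because $G\lesssim Tm/\Delta$ and $\Delta\gtrsim T^{3/8}$.

Sum over $j$ by Cauchy's inequality, and over $B$ trivially. Using \eqref{eq:normal} and \eqref{eq:scales}, we find that $\cS\lesssim\cS_1+\cS_2$, where
\begin{align*}
\cS_1^6&=\Bigl(\frac{\sigma N\beta m^2}{JR}\Bigr)^3\frac{A_0A_1^2}{\lambda\ell^2}\lesssim\sigma^2(N\beta)^3m^9n^2\Bigl(\frac1{\Delta^2}+\frac{m^4}{G^2}\Bigr),\\
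\cS_2^4&=\Bigl(\frac{\sigma N\beta m^2}{JR}\Bigr)^2\frac{A_1^2}\lambda\lesssim\frac{(N\beta)^2m^7}G.
\end{align*}
Recall that $G\geq\Delta=U/(\sigma n)$. The first term in the bound for $\cS_1^6$ is $\lesssim D^3n^{13}/U^2$. By \eqref{eq:cases}, the second is $\lesssim Dn^{15}/U^2$ if $G>G_*$, and $\lesssim D^{3/2}n^{14}/U^2$ otherwise. Likewise $\cS_2^4\lesssim Dn^7/U$ if $G>G_*$, and $\cS_2^4\lesssim Dn^6/(\sigma U)$ otherwise. Hence, by \eqref{eq:range1},
\begin{equation*}
\cS_1^6\lesssim\frac{D^3n^{13}}{U^2}=\frac{(Rn^3)^8}{T^5}\leq1,\qquad
\cS_2^4\lesssim\frac{Dn^7}U=\frac{(Rn^3)^3n^2}{T^2}\leq1.
\end{equation*}
This contradicts Lemma \ref{lem:pairs} when $\eta$ is small and $T$ is large.
\end{proof}

\section{Proofs of Theorem \ref{thm:2} and Corollary \ref{cor:moments}}
When $V>T^{1/8}$ the parameter $n$ is larger, and it pays to use the sum over $B$. We keep the notation of the previous section, including \eqref{eq:standing}, and give two further bounds for $\cS$.

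\begin{Lem}\label{lem:Gram}
Suppose that $D^{13/2}\leq R$ and $U\geq\max\{nT^{0.35},Dn^3,D^3n\}$. Then $\cS\lesssim1$.
\end{Lem}

\begin{proof}
We use \eqref{eq:h} and \eqref{eq:midpoint}. Let
\begin{equation*}
\mathcal R=\max_{B,p}\sum_{B',p'}\Bigl|\int W(\omega)^2e^{i(\Phi_{B,p}(\omega)-\Phi_{B',p'}(\omega))}\,d\omega\Bigr|.
\end{equation*}
The Hal\'asz--Montgomery inequality gives $\sum_{B,p}|I_B(p)|^2\leq\mathcal R\|h\|^2$. By Cauchy's inequality and \eqref{eq:normal}, it follows that $\cS^2\lesssim\sigma N\beta\mathcal R/R$.

Write $\Phi'_{B,p}=q^{-1/2}$, where $q=(B+\Theta(u,\omega))/\alpha^2\asymp m^2/G^2$. Put $A=G^2/\alpha^2\asymp1$, and define $A'$ and $u'$ similarly. Then
\begin{equation*}
\Phi_{B,p}'-\Phi'_{B',p'}=\lambda\,b(\omega)\,(c_0+c_1\omega^2+c_2\omega^{-2}),
\end{equation*}
where $b\asymp1$ has bounded derivatives, and
\begin{equation*}
c_0=A'B'-AB,\qquad2c_1=A'u'^{-2}-Au^{-2},\qquad2c_2=A'u'^2-Au^2.
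\end{equation*}
We have $|u-u'|\ll|c_1|+|c_2|\ll1$.

Fix $p'$. If $|c_0|$ exceeds a large constant, the integral is $O((1+\lambda|c_0|)^{-2})$, and these values of $B'$ contribute $O(1/\lambda)$ in all. There are $O(1)$ other values. The Wronskian of $1$, $\omega^2$ and $\omega^{-2}$ does not vanish. So at each point one of the first three derivatives of the phase is $\gg\lambda\sum|c_j|$, and all its derivatives are $\ll\lambda\sum|c_j|$. By van der Corput's lemma the integral is then $O(\min\{1,(\lambda|u-u'|)^{-1/3}\})$.

By Lemma \ref{lem:regular}(i), the number of $p'$ with $|u-u'|\leq\rho$ is $\lesssim N(D+R\min\{1,\rho/\sigma\})$. Summing over dyadic $\rho$ gives $\mathcal R\lesssim N(D+R(\sigma\lambda)^{-1/3}+R/\lambda)$. Therefore
\begin{equation*}
\cS^2\lesssim\frac{D^3}R+\sigma N^2\beta\bigl((\sigma\lambda)^{-1/3}+\lambda^{-1}\bigr).
\end{equation*}
The first term is at most one. If $G\leq G_*$, then by \eqref{eq:cases} the second is
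\begin{equation*}
\lesssim D(\sigma\Delta)^{-1/3}+\frac{Dn^2}\Delta\lesssim\Bigl(\frac{D^3n}U\Bigr)^{1/3}+\frac{Dn^3}U\ll1.
\end{equation*}
If $G>G_*$, then $\lambda\gg U/n^3\geq1$, so $\lambda^{-1}$ may be omitted. By \eqref{eq:cases}, the cube of what remains is
\begin{equation*}
\frac{\sigma^2N^6(m\beta)^3}G\lesssim\frac{D^6n^2}{G_*}=\frac{D^{13/2}}R\leq1.\qedhere
\end{equation*}
\end{proof}

\begin{Lem}\label{lem:vdC}
Suppose that $D^3\leq n$. Then $\cS\lesssim1$.
\end{Lem}

\begin{proof}
Here we use the original definition of $I_B(p)$. Fix $p$, let $t,t'$ lie in the support of $\nu$, and put $X=|t-t'|/G'$. As a function of the real variable $B\asymp m^2$, the difference
\begin{equation*}
F(B)=\Phi_{B,p}(\sqrt{t/T})-\Phi_{B,p}(\sqrt{t'/T})
\end{equation*}
satisfies $|F'|\asymp Xm^{-2}$ and $|F''|\asymp Xm^{-4}$. The Kusmin--Landau inequality and the second derivative test give
\begin{equation*}
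\frac1{m^2}\sum_{m^2\leq B<2m^2}e^{iF(B)}\ll\frac{X^{1/2}}{m^2}+\frac1{1+X}.
\end{equation*}

Split the integral $I_B(p)$ into $O(T/L)$ intervals $\mathcal I$ of length $L=\min\{T,D^2n^2G'\}$, and write $\nu(\mathcal I)=\int_{\mathcal I}\nu$. By \eqref{eq:nu}, the mean square over $B$ of the integral over $\mathcal I$ is
\begin{equation*}
\lesssim\nu(\mathcal I)^2Dn/m^2+\nu(\mathcal I)\beta G'.
\end{equation*}
Since $\|\nu\|_1\lesssim R\Delta$, Cauchy's inequality yields
\begin{equation*}
\frac1{m^2}\sum_B|I_B(p)|\lesssim\frac{R\Delta(Dn)^{1/2}}m+\Bigl(\frac{R\Delta\beta G'T}L\Bigr)^{1/2}.
\end{equation*}
Summing over $p$ and using \eqref{eq:scales}, we obtain
\begin{equation*}
\cS^2\lesssim\frac{D^3}n+\frac{\sigma N^2m^2\beta G'}L.
\end{equation*}
The last term is $\lesssim1$ if $L=D^2n^2G'$. If $L=T$, it is $\lesssim N(G)^2N(G')/R$. Both $N(G)$ and $N(G')$ are $\lesssim D$. Since $GG'\ll G_*^2$, one of them is $\lesssim D^{1/2}$ by Lemma \ref{lem:regular}(ii). The term is therefore $\lesssim D^{5/2}/R\leq1$, by \eqref{eq:standing}.
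\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
First let $T^{1/8}\leq V\leq T^{23/168}$, and suppose that $S$ exists with $R=T^{26/15+\varepsilon}V^{-52/5}$. Then
\begin{equation*}
D=T^{4/15-\varepsilon/4}V^{-8/5},\qquad n=T^{-11/15-3\varepsilon/4}V^{32/5}.
\end{equation*}
Hence $D^{13/2}\leq R$, $T^{1/22}\leq D\leq T^{1/15}$, $n\leq T^{1/7}$ and $U\geq T^{1/2-\delta}$. As $1/15+3/7<1/2$, both \eqref{eq:standing} and the hypotheses of Lemma \ref{lem:Gram} hold. This contradicts Lemma \ref{lem:pairs}.

Next let $T^{23/168}\leq V\leq T^{3/20}$, and take $R=T^{41/21+\varepsilon}V^{-12}$. Now
\begin{equation*}
D=T^{1/21-\varepsilon/4},\qquad n=T^{-20/21-3\varepsilon/4}V^8\geq D^3.
\end{equation*}
Also $R\geq T^{16/105}\geq D^{5/2}$ and $U/n^2\geq T^{1/10}$, so \eqref{eq:standing} holds. Lemma \ref{lem:vdC} again contradicts Lemma \ref{lem:pairs}.

Finally let $V\geq T^{3/20}$. Theorem 8.2 of \cite{Iv}, with the exponent pair $(2/7,4/7)$, gives
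\begin{equation*}
R(T,V)\lesssim TV^{-6}+T^3V^{-19}.
\end{equation*}
By Bourgain's bound \cite[Theorem 5]{Bo} we may assume that $V\lesssim T^{13/84}$. Thus $V^{12}R(T,V)\lesssim T^{27/14}+T^{39/20}$, and both exponents are smaller than $41/21$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:moments}]
The set of $t\in[T,2T]$ with $|\zeta(1/2+it)|\geq V$ has measure at most $2R(T,V)$. Hence
\begin{equation*}
\int_T^{2T}|\zeta(1/2+it)|^k\,dt\ll T+(\log T)\max_{V\geq1}V^kR(T,V).
\end{equation*}
Let $6\leq k\leq12$. Apart from a factor $T^\varepsilon$, Theorem \ref{thm:1} bounds $V^kR(T,V)$ by $T^{(2k+7)/16}$ when $V\leq T^{1/8}$. Theorem \ref{thm:2} bounds it by $T^{(23k+52)/168}$ when $V\geq T^{23/168}$. In between, the bound $T^{26/15}V^{k-52/5}$ is monotonic in $V$, and at each endpoint it is no larger than the bound just given there. The larger of the two exponents is $\vartheta(k)$, and we sum over dyadic ranges of $t$. For $4\leq k\leq6$, apply H\"older's inequality between the fourth and sixth moments.
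\end{proof}

\section{Discussion and further questions}
We have not improved the exponent in the pointwise bound $E_2(T)\ll T^{2/3}(\log T)^{10/3}$ of \cite{DPT}. Our argument uses the sparseness of $S$ in an essential way. It says nothing about a small bias in $|\zeta(1/2+it)|^4$ spread over a whole interval of length $T^{2/3}$.

The threshold $T^{3/32}$ comes from the exponent six in \eqref{eq:decoupling}. Suppose, heuristically, that $S$ were evenly spaced and that the integrals $I_B(p)$ had their square-root size $R^{1/2}\Delta$ on average. Then $D^2\leq R$ would suffice for $\cS\lesssim1$. This corresponds to $M_8(T)\ll T^{4/3+\varepsilon}$ and $M_6(T)\ll T^{7/6+\varepsilon}$, which we cannot prove, and which appear to be the limit of Lemma \ref{lem:pairs}.

For the twelfth moment, the most wasteful step is the use of the third derivative in Lemma \ref{lem:Gram}. It is needed only when the graphs of two functions $\Phi'_{B,p}$ are nearly tangent. A good count of such tangencies should increase the saving $1/21$.

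\begin{thebibliography}{99}
\bibitem{BHR} F. Ballesta-Yag\"ue, J. Hickman and H. Roy, \emph{Oscillatory integral operators of arbitrary signature: beyond the universal estimates}, arXiv:2611.26265.
\bibitem{BR} J. Bernstein and A. Reznikov, \emph{Subconvexity bounds for triple $L$-functions and representation theory}, Ann. of Math. (2) \textbf{172} (2010), 1679--1718.
\bibitem{BI} E. Bombieri and H. Iwaniec, \emph{On the order of $\zeta(\frac12+it)$}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{13} (1986), 449--472.
\bibitem{Bo} J. Bourgain, \emph{Decoupling, exponential sums and the Riemann zeta function}, J. Amer. Math. Soc. \textbf{30} (2017), 205--224.
\bibitem{CIW} A. Carbery, M. Iliopoulou and H. Wang, \emph{Some sharp inequalities of Mizohata--Takeuchi-type}, arXiv:2302.11877.
\bibitem{DPT} B. Durkan, N. Paloj\"arvi and T. S. Trudgian, \emph{The error term of the fourth moment of the Riemann zeta-function}, arXiv preprint, 2025.
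\bibitem{FP} A. de Faveri and M. Pandey, \emph{The sixth moment of the Riemann zeta function}, arXiv:2610.01035.
\bibitem{GIOW} L. Guth, A. Iosevich, Y. Ou and H. Wang, \emph{On Falconer's distance set problem in the plane}, Invent. Math. \textbf{219} (2020), 779--830.
\bibitem{GM} L. Guth and J. Maynard, \emph{New large value estimates for Dirichlet polynomials}, arXiv:2405.20552.
\bibitem{GSW} L. Guth, N. Solomon and H. Wang, \emph{Incidence estimates for well spaced tubes}, Geom. Funct. Anal. \textbf{29} (2019), 1844--1863.
\bibitem{HB} D. R. Heath-Brown, \emph{The twelfth power moment of the Riemann zeta-function}, Quart. J. Math. Oxford (2) \textbf{29} (1978), 443--462.
\bibitem{ILX} A. Iosevich, B. Liu and Y. Xi, \emph{Microlocal decoupling inequalities and the distance problem on Riemannian manifolds}, Amer. J. Math. \textbf{144} (2022), 1601--1639.
\bibitem{Iv} A. Ivi\'c, \emph{The Riemann Zeta-Function}, Wiley, New York, 1985.
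\bibitem{IM} A. Ivi\'c and Y. Motohashi, \emph{The mean square of the error term for the fourth power mean of the zeta-function}, Proc. London Math. Soc. (3) \textbf{69} (1994), 309--329.
\bibitem{Iw} H. Iwaniec, \emph{Fourier coefficients of cusp forms and the Riemann zeta-function}, S\'em. Th\'eor. Nombres Bordeaux 1979--1980, Exp. 18.
\bibitem{Ju} M. Jutila, \emph{Lectures on a Method in the Theory of Exponential Sums}, Tata Institute of Fundamental Research, Bombay, 1987.
\end{thebibliography}
\end{document}
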